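# Minimal witnesses for Markov decision processes are inapproximable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A witnessing subsystem explains why a Markov decision process (MDP) reaches its goal with a given probability. We show that the smallest witness is NP-hard to approximate within $N^{1-\varepsilon}$, where $N$ is the number of states. The exponent is optimal. For maximal reachability, hardness persists when the smallest witness has probability 1 and the algorithm may return one of exponentially small probability. For minimal reachability, and hence for Markov chains, any constant additive slack in the probability permits a constant-factor approximation. The reduction is deterministic and does not use the PCP theorem. It also gives optimal $N^{1-\varepsilon}$ NP-hardness for Minimum Monotone Satisfying Assignment on circuits and for Target Set Selection. To our knowledge, no polynomial factor was known to be NP-hard for any of these problems.

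## 1. Introduction

We follow Funke, Jantsch and Baier [1]. An MDP has two absorbing states, goal and fail, and a set $V$ of $N$ further states, including an initial state $v_0$. Every scheduler reaches goal or fail almost surely.

For $W\subseteq V$, redirect to fail all transitions into $V\setminus W$. Let $p^{\max}(W)$ and $p^{\min}(W)$ be the resulting maximal and minimal probabilities of reaching goal from $v_0$. Both are 0 if $v_0\notin W$. The set $W$ is a *witness* for $\Pr^{\max}\ge\lambda$ if $p^{\max}(W)\ge\lambda$, and likewise for $\Pr^{\min}$. The definition in [1] also allows deleting single transitions, which does not change the least number of states needed.

Witnesses serve as counterexamples in probabilistic model checking, and they are useful when they are small. They are computed either by integer programming or by heuristics without guarantees [1, 3]. We ask whether any efficient method can guarantee a small witness when one exists.

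### Previous results

**Witnesses.** Exact minimization is NP-hard for MDPs [2], for acyclic Markov chains [1], and for Markov chains of bounded width [4]. Chadha and Viswanathan [2, Theorem 3.7] exclude a factor $2^{\log^{1-\varepsilon}N}$ for counterexamples to general PCTL safety formulas, unless NP has quasi-polynomial algorithms.

**Minimum Monotone Satisfying Assignment (MMSA)** asks for the fewest true inputs that satisfy an AND/OR circuit [5, 6]. Dinur and Safra [7] proved NP-hardness within $2^{\log^{1-o(1)}N}$, a factor that is $N^{o(1)}$. Charikar, Naamad and Wirth [8] obtained $N^{1/3-\varepsilon}$ under an average-case conjecture on planted dense subgraphs. See [9, 10] for recent accounts. Umans [11] proved polynomial hardness for a different problem, in which the circuit may use negations.

**Target Set Selection** has as input an undirected graph with vertex thresholds. A vertex becomes active once its number of active neighbours reaches its threshold. One seeks the fewest initially active vertices (*seeds*) that eventually activate the whole graph. Chen [12] excluded a factor $2^{\log^{1-\varepsilon}N}$ unless NP has quasi-polynomial algorithms. Under the planted conjecture, [8] excluded $N^{1/2-\varepsilon}$.

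Polynomial NP-hardness was recently established for lattice and coding problems. In particular, Hair and Sahai [13] prove a factor $N^{1-\varepsilon}$ for the minimum distance of linear codes. Those results concern general linear systems. We know of no reduction from them to the problems above, and we do not use them.

### New results

Call an MDP *simple* if it is acyclic, has no transition to fail, and each state in $V$ either chooses among at most two successors or tosses a fair coin between two successors. A simple MDP reaches goal with probability 1 under every scheduler.

All hardness statements below use deterministic polynomial-time many-one reductions.

**Theorem 1.** Fix $0<\varepsilon<1/2$. For simple MDPs with $N$ states, both of the following promise problems are NP-hard.

(a) Distinguish between these cases:

- some $W$ with $|W|\le N^{\varepsilon}$ has $p^{\max}(W)=1$;
- every $W$ with $|W|\le N^{1-\varepsilon}$ has $p^{\max}(W)\le 2^{-N^{\varepsilon/4}}$.

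(b) Given also a rational $\lambda>0$, distinguish between these cases:

- some $W$ with $|W|\le N^{\varepsilon}$ has $p^{\min}(W)\ge\lambda$;
- every $W$ with $|W|\le N^{1-\varepsilon}$ has $p^{\min}(W)=0$.

Returning the whole system is an $N$-approximation, so the exponent is optimal. By [1, Corollary 5.5], the same bounds hold for the number of nonzero entries of a Farkas certificate.

**Theorem 2.** Fix $0<\varepsilon<1/2$. For each of the following problems it is NP-hard to distinguish optimum at most $N^\varepsilon$ from optimum greater than $N^{1-\varepsilon}$:

(a) MMSA on circuits of fan-in two with $N$ nodes, counting both inputs and gates;

(b) Target Set Selection on undirected $N$-vertex graphs with thresholds in $\{1,2\}$.

The constant probability gap in Theorem 1(a) has no analogue for $\Pr^{\min}$.

**Theorem 3.** Let $0<\theta<\lambda$ be rational. Suppose an MDP, possibly cyclic, has a witness for $\Pr^{\min}\ge\lambda$ with $m$ states. Solving one linear program yields a set $W$ with
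$$|W|\le m/\theta,\qquad p^{\min}(W)\ge\frac{\lambda-\theta}{1-\theta}\ge\lambda-\theta .$$
In particular, this applies to Markov chains.

Thus the two kinds of witness treated uniformly in [1] behave very differently. With constant slack, one admits a constant-factor approximation and the other admits essentially none.

### The idea

We encode an assignment by hash values of its restrictions to dyadic intervals. Even a very large set of hash values is consistent with only polynomially many candidate strings. A general circuit could list the candidates and test each one, as in Umans's approach [11].

In a monotone circuit, the danger is that different checks are passed by different candidates. We prevent this by asking for a fingerprint that is injective on the candidates, and running each check jointly with that fingerprint. It suffices to remember two claims at a time, so the circuit has polynomial size. Fingerprints are not inputs, so they add no weight. Self-composition then makes the number of gates nearly linear in the number of inputs.

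The pattern "AND over hash functions, OR over hash values" appears in Marx's parameterized reduction [14]. The recursive checking of claims is in the spirit of sum-check [15]. Self-composition for MMSA is used in [6]. Lemma 4 is a version of the folded Reed–Solomon interpolation argument of [16, 17].

## 2. Circuits and rejection probabilities

A *circuit* is an acyclic graph of inputs and binary AND and OR gates, with one output. Its size is its number of nodes. We temporarily allow the constants 0 and 1. Write $C(X)$ for the value of $C$ when exactly the inputs in $X$ are true.

Define the *rejection probability* $\rho_X(g)$ of a node $g$ as follows. It is 0 at true inputs and the constant 1. It is 1 at false inputs and the constant 0. At gates,
$$\rho_X(g\vee g')=\min\{\rho_X(g),\rho_X(g')\},\qquad 
\rho_X(g\wedge g')=\tfrac12\bigl(\rho_X(g)+\rho_X(g')\bigr).$$
So $1-\rho_X(g)$ is the best probability of reaching a true leaf from $g$, when a player moves at OR gates and a fair coin moves at AND gates. In particular, $g$ is true exactly when $\rho_X(g)=0$. We write $\rho_X(C)$ for the value at the output.

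Every large conjunction below has a number of terms that is a power of two, and is implemented by a complete binary tree. Its rejection probability is therefore the average over its terms. For a large disjunction it is the minimum.

A *proof* is a set of nodes that contains the output, both children of each of its AND gates, and at least one child of each of its OR gates. We use this notion only for circuits without constants. If $C(X)=1$, the true nodes form a proof. Conversely, the inputs in any proof satisfy $C$.

## 3. Two families of linear maps

Fix an integer $s\ge7$, to be chosen in terms of $\varepsilon$. Let $\varphi$ be a 3-CNF formula. By adding unused variables and repeating clauses, assume that it has exactly $n$ variables and $n$ clauses, where $n\ge2s$ is a sufficiently large power of two. Put
$$q=n^s,\qquad h=n^{s-2},\qquad M=q^s=n^{s^2},\qquad K=h^s,\qquad k=n^{s+2},\qquad Q=M^5 .$$
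All these numbers are powers of two and are polynomial in $n$. The fields $\mathbb F_q$ and $\mathbb F_Q$, and a generator $\gamma$ of $\mathbb F_q^*$, can be constructed by exhaustive search.

Identify $u\in\mathbb F_2^n$ with the polynomial $u(Y)=\sum_{i=1}^n u_iY^{i-1}$. Let $Z=\mathbb F_q^s$, so that $|Z|=M$. Define the $\mathbb F_2$-linear maps
$$e_r(u)=\bigl(u(r),u(\gamma r),\dots,u(\gamma^{s-1}r)\bigr)\in Z\qquad(r\in\mathbb F_q),$$
$$f_x(u)=u(x)\in\mathbb F_Q\qquad(x\in\mathbb F_Q).$$
The $e_r$ are the hashes and the $f_x$ are the fingerprints. For $X\subseteq Z$, let
$$L(X)=\{u\in\mathbb F_2^n:\ e_r(u)\in X\text{ for more than }q/2\text{ values of }r\}.$$

**Lemma 4.** If $|X|<K$, then $|L(X)|<M$.

*Proof.* There are $h^s>|X|$ monomials in $s$ variables of degree less than $h$ in each variable. Hence some nonzero $\mathbb F_q$-linear combination $R$ of them vanishes on $X$.

Let $u\in L(X)$. The polynomial
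$$R\bigl(u(Y),u(\gamma Y),\dots,u(\gamma^{s-1}Y)\bigr)$$
has degree less than $shn\le q/2$ and has more than $q/2$ roots. It is therefore zero.

Let $\xi$ be a root of $Y^{q-1}-\gamma$ in an algebraic closure of $\mathbb F_q$. Then $\xi^{q^i}=\gamma^i\xi$ for all $i$. So $\xi$ has $q-1\ge n$ distinct conjugates over $\mathbb F_q$, and $u\mapsto u(\xi)$ is injective on $\mathbb F_2^n$. Moreover, $u(\gamma^i\xi)=u(\xi)^{q^i}$.

Substituting $Y=\xi$ shows that, for each $u\in L(X)$, the element $u(\xi)$ is a root of
$$R\bigl(T,T^q,\dots,T^{q^{s-1}}\bigr).$$
Since $h\le q$, distinct monomials of $R$ give distinct powers of $T$. So this polynomial is nonzero, and its degree is less than $q^s=M$. ∎

**Lemma 5.** If $B\subseteq\mathbb F_2^n$ and $|B|\le M^2$, then $f_x$ is injective on $B$ for at least half of all $x\in\mathbb F_Q$.

*Proof.* Two distinct elements of $B$ agree at fewer than $n$ points. So at most $nM^4/2\le Q/2$ values of $x$ cause a collision. ∎

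## 4. The basic circuit

**Proposition 6.** One can construct in polynomial time a constant-free circuit $C$, with inputs indexed by $Z$ and size at most $M^{32}$, such that:

1. if $\varphi$ is satisfiable, then $C(X)=1$ for some $X$ with $|X|\le k$;
2. if $\varphi$ is unsatisfiable, then $\rho_X(C)\ge n^{-7}$ for every $X$ with $|X|<K$.

Every gate of $C$ has two distinct children, and every node is reachable from the output.

### Construction

For a clause $c$, let $\pi_c$ be the projection of $\mathbb F_2^n$ onto the variables of $c$.

A *claim* is a pair $\alpha=(\ell,y)$, where $\ell$ is one of the linear maps $e_r,f_x,\pi_c$ and $y$ lies in its codomain. A vector $u$ *satisfies* $\alpha$ if $\ell(u)=y$. A *splitting* of $\alpha$ is a pair of claims $\alpha_0=(\ell,y_0)$ and $\alpha_1=(\ell,y_1)$ with $y_0+y_1=y$.

Let $I$ range over the $2n-1$ dyadic intervals of $[n]=\{1,\dots,n\}$. If $|I|>1$, its two halves are $I_0$ and $I_1$. Let $U_I\subseteq\mathbb F_2^n$ be the space of vectors supported in $I$. Write $\mathrm{in}_z$ for the input indexed by $z\in Z$.

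We define gates $S_I,H_I,P_I$ in that order, for intervals of increasing length and for all claims $\alpha,\beta,\sigma$.

If $|I|=1$, then $S_I(\alpha,\beta)$ is the constant that says whether some $u\in U_I$ satisfies both $\alpha$ and $\beta$. If $|I|>1$, put
$$S_I(\alpha,\beta)=\bigvee_{\text{splittings of }\alpha\text{ and }\beta}
\Bigl[P_{I_0}(\alpha_0,\beta_0)\wedge P_{I_1}(\alpha_1,\beta_1)\Bigr].\tag{1}$$
For every $I$, put
$$H_I(\sigma)=\bigwedge_{r\in\mathbb F_q}\ \bigvee_{z\in Z}
\Bigl[\mathrm{in}_z\wedge S_I\bigl(\sigma,(e_r,z)\bigr)\Bigr],\tag{2}$$
$$P_I(\alpha,\beta)=\bigwedge_{x\in\mathbb F_Q}\ \bigvee_{\substack{\sigma=(f_x,y)\\ y\in\mathbb F_Q}}
\Bigl[\bigl(S_I(\sigma,\alpha)\wedge S_I(\sigma,\beta)\bigr)\wedge H_I(\sigma)\Bigr].\tag{3}$$
Finally, put
$$G=\bigwedge_{x\in\mathbb F_Q}\ \bigvee_{y\in\mathbb F_Q}\ \bigwedge_{c}\ \bigvee_{w\models c}
S_{[n]}\bigl((f_x,y),(\pi_c,w)\bigr),
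\qquad C=G\vee\bigwedge_{z\in Z}\mathrm{in}_z .\tag{4}$$
Here $w$ ranges over the assignments to the variables of $c$ that satisfy $c$.

Each named gate is built once and shared. There are at most $Q^2+qM+8n\le2Q^2$ claims, and hence $O(nQ^4)$ named gates. Each instance of (1)–(3) adds $O(Q^2)$ nodes, and (4) adds $O(nQ^2)$. The total is $O(nQ^6)=O(nM^{30})$, which is at most $M^{32}$ for large $n$.

### Completeness

Let $a$ satisfy $\varphi$. Let $a_I\in U_I$ be the vector that agrees with $a$ on $I$. Put
$$X=\{e_r(a_I): r\in\mathbb F_q,\ I\text{ dyadic}\}.$$
Then $|X|\le2nq\le k$.

We show by induction that $S_I$, $H_I$ and $P_I$ are true whenever $a_I$ satisfies the claims in their arguments. For $S_I$ with $|I|=1$, this is the definition. In (1), split each claim $(\ell,y)$ using the values $\ell(a_{I_0})$ and $\ell(a_{I_1})$. In (2), choose $z=e_r(a_I)$. In (3), choose $y=f_x(a_I)$.

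Choosing $y=f_x(a)$ and $w=\pi_c(a)$ in (4) now gives $C(X)=1$.

### Soundness

Fix $X$ with $|X|<K$, and write $\rho=\rho_X$. Define
$$A_I=L(X)\cap U_I,\qquad
B_I=\begin{cases}U_I&\text{if }|I|=1,\\ \{u_0+u_1:\ u_0\in A_{I_0},\ u_1\in A_{I_1}\}&\text{if }|I|>1.\end{cases}$$
Then $B_I\subseteq U_I$, and Lemma 4 gives $|B_I|\le M^2$. These sets depend only on $X$, and not on any claim or fingerprint.

We prove the following two statements by induction on $|I|$, for all claims $\alpha,\beta$.

- **(S)** If no element of $B_I$ satisfies both $\alpha$ and $\beta$, then $\rho(S_I(\alpha,\beta))\ge|I|^{-5}$.
- **(P)** If no element of $A_I$ satisfies both $\alpha$ and $\beta$, then $\rho(P_I(\alpha,\beta))\ge|I|^{-5}/16$.

For $|I|=1$, statement (S) holds by definition.

*(P) for $I_0$ and $I_1$ implies (S) for $I$.* Consider any term of (1). Suppose that for both $j=0,1$, some $u_j\in A_{I_j}$ satisfied $\alpha_j$ and $\beta_j$. By linearity, $u_0+u_1\in B_I$ would satisfy $\alpha$ and $\beta$, contrary to the hypothesis. So (P) applies to at least one half. The term therefore has rejection probability at least
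$$\frac12\cdot\frac{(|I|/2)^{-5}}{16}=|I|^{-5}.$$

*(S) for $I$ implies (P) for $I$.* Put $\delta=|I|^{-5}$. Fix an $x$ for which $f_x$ is injective on $B_I$, and any $\sigma=(f_x,y)$. We show that the bracket in (3) has rejection probability at least $\delta/8$.

Suppose first that no element of $B_I$ satisfies both $\sigma$ and $\alpha$, or that none satisfies both $\sigma$ and $\beta$. Then (S) shows that the bracket has rejection probability at least $\delta/4$.

Otherwise, by injectivity, exactly one $u\in B_I$ satisfies $\sigma$, and this $u$ satisfies both $\alpha$ and $\beta$. The hypothesis of (P) gives $u\notin A_I$, and so $u\notin L(X)$. Thus $e_r(u)\notin X$ for at least half of all $r$. For each such $r$, consider the terms of the disjunction in (2).

- If $z=e_r(u)$, then $\mathrm{in}_z$ is false, so the term has rejection probability at least $1/2$.
- If $z\ne e_r(u)$, then no element of $B_I$ satisfies both $\sigma$ and $(e_r,z)$. By (S), the term has rejection probability at least $\delta/2$.

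Hence $\rho(H_I(\sigma))\ge\delta/4$, and the bracket in (3) has rejection probability at least $\delta/8$.

By Lemma 5, this argument applies to at least half of all $x$. So $\rho(P_I(\alpha,\beta))\ge\delta/16$, which completes the induction.

Now let $\varphi$ be unsatisfiable. Fix an $x$ for which $f_x$ is injective on $B_{[n]}$, and any $y$. At most one $u\in B_{[n]}$ has $f_x(u)=y$. Choose a clause $c$ that this $u$ violates, or any clause if there is no such $u$. For every $w\models c$, statement (S) gives
$$\rho\Bigl(S_{[n]}\bigl((f_x,y),(\pi_c,w)\bigr)\Bigr)\ge n^{-5}.$$
Therefore $\rho(G)\ge\frac12\cdot\frac1n\cdot n^{-5}\ge n^{-7}$. The conjunction of all inputs has rejection probability $1-|X|/M\ge1/2$. Hence $\rho(C)\ge n^{-7}$.

### Removing constants

Repeatedly replace $g\wedge1$, $g\vee0$, $g\wedge g$ and $g\vee g$ by $g$. Replace $g\wedge0$ by 0 and $g\vee1$ by 1. Then delete unreachable nodes. These steps preserve the Boolean function and never decrease a rejection probability.

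When all inputs are false, all $H$ and $P$ gates are false, and so $G$ is false. Thus $G$ does not simplify to 1. The final conjunction in (4) therefore survives and keeps all inputs reachable. This proves Proposition 6. ∎

## 5. Making the gap nearly linear

Let $C_0$ be a single input. Obtain $C_{j+1}$ from $C$ by replacing each input with its own copy of $C_j$. Put $D=C_s$. Its inputs are indexed by $Z^s$.

**Proposition 7.** The size of $D$ is between $M^s$ and $M^{s+32}$. Moreover:

1. if $\varphi$ is satisfiable, then $D$ has a proof with at most $M^{34}$ nodes;
2. if $\varphi$ is unsatisfiable, then $\rho_X(D)\ge1/M$ whenever $|X|<M^{s-2}$.

*Proof.* The circuit has $M^s$ inputs and consists of $1+M+\dots+M^{s-1}\le M^s$ copies of $C$. This gives the size bounds.

Suppose $\varphi$ is satisfiable. Take a proof for $C$ containing at most $k$ inputs. Use it in the top copy of $C$, and recursively in the copies attached to those inputs. This uses at most $1+k+\dots+k^{s-1}\le k^s\le M^2$ copies, and hence at most $M^{34}$ nodes.

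Suppose $\varphi$ is unsatisfiable. We show by induction that $|X|<K^j$ implies $\rho_X(C_j)\ge n^{-7j}$. For $j=0$, the set $X$ is empty and the claim holds.

Now let $X$ be a set of fewer than $K^{j+1}$ inputs of $C_{j+1}$. Let $X'\subseteq Z$ index the copies of $C_j$ that contain at least $K^j$ elements of $X$. Then $|X'|<K$. The output of every other copy has rejection probability at least $n^{-7j}$. Minimum and average are monotone and commute with multiplication by positive scalars, so
$$\rho_X(C_{j+1})\ge n^{-7j}\rho_{X'}(C)\ge n^{-7(j+1)}.$$
Finally, $K^s=M^{s-2}$, and $n^{-7s}\ge1/M$ because $s\ge7$. ∎

**Proof of Theorem 2(a).** The least weight of a satisfying assignment of $D$ is at most $M^{34}$ if $\varphi$ is satisfiable. Otherwise it is at least $M^{s-2}$. Choose $s$ so large that $34\le\varepsilon s$ and $(1-\varepsilon)(s+32)<s-2$. ∎

The same gap holds for the size of the smallest proof, also known as the minimum solution subgraph of an AND/OR graph.

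## 6. Hardness of witnesses

**Proof of Theorem 1(a).** Put $t=\lceil\varepsilon s/2\rceil$. Take $M^{t+1}$ copies of $D$, and make their nodes the states of an MDP.

- At an OR gate, the scheduler chooses a child.
- At an AND gate, a fair coin chooses a child.
- From an input, the process moves to the output node of the next copy, or to goal in the last copy.

The initial state is the output node of the first copy. This MDP is simple, and
$$M^{s+t+1}\le N\le M^{s+t+33}.$$

If $\varphi$ is satisfiable, let $W$ be the union of the proofs from Proposition 7, one in each copy. The scheduler can keep the process inside $W$ until it reaches goal. So $p^{\max}(W)=1$ and $|W|\le M^{t+35}$.

If $\varphi$ is unsatisfiable, let $|W|<M^{s-2}$, and let $X_i$ be the set of inputs of copy $i$ that lie in $W$. Conditioned on any history entering copy $i$, the probability of crossing that copy inside $W$ is at most $1-\rho_{X_i}(D)\le1-1/M$. Therefore
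$$p^{\max}(W)\le(1-1/M)^{M^{t+1}}\le2^{-M^t}.$$

Since $t/s\to\varepsilon/2$, every sufficiently large $s$ satisfies
$$t+35\le\varepsilon s,\qquad(1-\varepsilon)(s+t+33)<s-2,\qquad t\ge\tfrac\varepsilon4(s+t+33).$$
These inequalities give $M^{t+35}\le N^\varepsilon$, $N^{1-\varepsilon}<M^{s-2}$ and $M^t\ge N^{\varepsilon/4}$, as required. ∎

**Proof of Theorem 1(b).** Use one copy of $D$ and exchange the roles. The scheduler moves at AND gates, and a fair coin moves at OR gates. Inputs lead to goal. Put $\lambda=2^{-N}$.

If $W$ is a proof, then every scheduler move stays in $W$, and every coin toss stays in $W$ with probability at least $1/2$. There are at most $N$ tosses, so $p^{\min}(W)\ge\lambda$.

Conversely, let $W$ be arbitrary and let $X$ be its set of inputs. By induction from the inputs upwards, every node that is false under $X$ has minimal probability 0 of reaching goal inside $W$. Indeed, a false AND gate has a false child that the scheduler can choose, and both children of a false OR gate are false. So $D(X)=0$ implies $p^{\min}(W)=0$.

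Now apply Proposition 7, with $s$ chosen as for Theorem 2(a). ∎

## 7. Target Set Selection

We prove Theorem 2(b). Seeds can be placed on gates as well as on inputs, so we need a version of $D$ that tolerates faulty gates.

We first construct a directed instance, in which thresholds count active in-neighbours. Each gate has arcs from its two children. AND gates have threshold 2 and OR gates have threshold 1. Let $\Omega=Z^s$.

### Overlapping copies of $D$

Create an input vertex $g_s(w)$ for each $w\in\Omega$. For $j=s-1,\dots,0$ and each $w\in\Omega$, create a fresh copy of the gates of $C$. Call its output $g_j(w)$, and use as its input $z$ the vertex
$$g_{j+1}(w_1,\dots,w_j,z,w_{j+2},\dots,w_s).$$
Call this copy *block* $(j,w)$. Block $(s,w)$ is the single vertex $g_s(w)$. We call the union of all blocks the *network*, and the vertices $g_0(w)$ its *outputs*.

The blocks feeding $g_0(w)$, including its own block, are the $(j,v)$ with $v_i=w_i$ for all $i>j$. They form a copy of $D$ whose input $v\in\Omega$ is $g_s(v)$.

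**Lemma 8.** Let $\varphi$ be unsatisfiable. Force some vertices of the network to be true, all lying in a set $F$ of blocks. Set the remaining inputs to false and evaluate the remaining gates. Then the fraction of true outputs is at most $|F|/M^{s-2}$.

*Proof.* Let $X_w$ be the set of inputs below those blocks of $F$ that feed $g_0(w)$. A block $(j,v)$ has $M^{s-j}$ inputs below it, and it feeds a fraction $M^{-(s-j)}$ of the outputs. So the average of $|X_w|$ over $w$ is at most $|F|$.

There are no constants, so making $X_w$ true makes every vertex of those blocks true. By monotonicity, if $g_0(w)$ is true in the forced evaluation, then $D(X_w)=1$. Proposition 7 then gives $|X_w|\ge M^{s-2}$. Markov's inequality finishes the proof. ∎

### Feedback

Identify $\Omega$ with $\{0,1\}^b$, where $2^b=M^s$. Put $d_0(w)=g_0(w)$. For $1\le i\le b$, add the gates
$$d_i(w)=d_{i-1}(w)\wedge d_{i-1}(w\text{ with bit }i\text{ flipped}).$$
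Add an arc from $d_b(w)$ to $g_s(w)$, and give $g_s(w)$ threshold 1.

Suppose $\varphi$ is satisfiable. Seed the at most $M^{34}$ inputs of a satisfying assignment of $D$. All outputs become active. Then all $d_i(w)$, all inputs, and finally all remaining gates become active.

Suppose $\varphi$ is unsatisfiable and that $m<M^{s-2}/6$ seeds activate everything. Activate the non-seed vertices one at a time. Consider the step at which more than half of the outputs first become active. Just before this step, at least $|\Omega|/2$ outputs are inactive.

Within the layers $d_0,\dots,d_b$ there is exactly one path from each $d_0(w')$ to each $d_b(w)$. Each vertex of these layers lies on exactly $|\Omega|$ of these paths. An active AND gate that is not a seed has both children active. So if $d_b(w)$ is active and $d_0(w')$ is inactive, the path between them contains a seed. Counting such paths gives
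$$\#\{w:d_b(w)\text{ is active}\}\cdot|\Omega|/2\le m|\Omega|.$$
Thus at most $2m$ of the vertices $d_b(w)$ are active, and at most $2m$ non-seed inputs are active.

Apply Lemma 8, forcing the seeds in the network and the active inputs. They lie in at most $3m$ blocks. Every network vertex that is active just after the step is true in this evaluation. So the fraction of active outputs is at most $3m/M^{s-2}<1/2$. This is a contradiction.

### Undirected graphs

We use a standard one-way gadget. Replace each arc $u\to v$ by new vertices $p,p',p''$, with thresholds $1,1,2$, and the edges
$$up,\quad up',\quad pp'',\quad p'p'',\quad p''v .$$
If $u$ is active, the whole gadget becomes active. So a seed inside the gadget can be moved to $u$ without loss.

If the gadget contains no seed, its first active vertex must be $p$ or $p'$, and this requires $u$ to be active already. The gadget therefore behaves exactly like the arc, and the optimum is unchanged.

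The directed instance has at most $(s+1)M^{s+32}+bM^s$ vertices and in-degree at most two. For large $n$, the undirected graph thus has between $M^s$ and $M^{s+33}$ vertices. Its optimum is at most $M^{34}$ if $\varphi$ is satisfiable, and at least $M^{s-2}/6$ otherwise. Taking $s$ large proves Theorem 2(b). ∎

## 8. Approximation with slack

We prove Theorem 3. A nonnegative *Farkas certificate* for $\Pr^{\min}\ge\lambda$ is a function $z:V\to\mathbb R_{\ge0}$, extended by $z(\mathrm{goal})=1$ and $z(\mathrm{fail})=0$, such that
$$z(v_0)\ge\lambda,\qquad z(v)\le\sum_{v'}\mathbf P(v,\alpha,v')\,z(v')$$
for every $v\in V$ and every action $\alpha$ enabled at $v$. Here $\mathbf P$ is the transition function.

We use two facts from [1, Lemma 3.1 and Theorem 5.4]:

- every certificate satisfies $z\le1$;
- a set $W\subseteq V$ is a witness exactly when it contains the support in $V$ of some certificate.

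Compute a certificate $z$ that minimizes $\sum_{v\in V}z(v)$. This linear program is the first iteration of the quotient-sum heuristic of [1]. By the two facts, its value is at most $m$. Hence
$$W=\{v\in V:z(v)>\theta\}$$
has at most $m/\theta$ elements.

Let $\psi(x)=\max\{0,x-\theta\}/(1-\theta)$. This function is convex and nondecreasing, with $\psi(0)=0$ and $\psi(1)=1$. By monotonicity and Jensen's inequality,
$$\psi(z(v))\le\psi\Bigl(\sum_{v'}\mathbf P(v,\alpha,v')\,z(v')\Bigr)\le\sum_{v'}\mathbf P(v,\alpha,v')\,\psi(z(v')).$$
So $\psi\circ z$ is a certificate for the threshold $\psi(\lambda)=(\lambda-\theta)/(1-\theta)$. Its support in $V$ is $W$, so $W$ is a witness for that threshold. ∎

## 9. What remains open

Both parts of Theorem 1 use nondeterminism. They do not determine the best approximation ratio for Markov chains when no slack is allowed. Theorem 2(a) uses shared gates and a recursion of logarithmic depth, so it does not settle MMSA for formulas or for circuits of constant depth.
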